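\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\operatorname T}
\newcommand{\M}{\operatorname M}
\newcommand{\vp}{{\vec p}}
\newcommand{\vq}{{\vec q}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\title{On rigidity and the bilinear multiplier problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the smooth transverse hypersurfaces in $\R^d\times\R^d$, $d\ge2$, that locally bound a bilinear Fourier multiplier for all exponents in the open Banach triangle: they are the hyperplanes and the cylinders over plane curves. A single estimate $L^p\times L^q\to L^r$ with $r>4$ already forces the hypersurface to involve only one linear coordinate of each frequency variable. For Riesz means of all positive orders this condition is necessary and sufficient. When $d=2$ we reduce the possible boundaries for $r>2$ to three explicit families, and we show that the triangular Hilbert transform loses all of its bounds under a cubic perturbation of its singular hyperplane.
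\end{abstract}
\maketitle

\section{Introduction}

Fefferman's solution of the ball multiplier problem \cite{Fef} is a rigidity theorem. If the characteristic function of a domain with smooth boundary is an $L^p$ Fourier multiplier for a single $p\ne2$, then the boundary is flat. Conversely, half-spaces are multipliers for all $1<p<\infty$. We seek the corresponding classification for the bilinear operators
\[
\T_D(f,g)(x)=\iint_D\hat f(\xi)\hat g(\eta)e^{2\pi i(\xi+\eta)\cdot x}\dd\xi\dd\eta,
\qquad D\subset\R^d\times\R^d .
\]

For $d=1$, curvature is not an obstruction. Muscalu \cite{Mus} treated curves whose tangents avoid three special directions, and Grafakos and Li \cite{GL06,GL26} treated the disc. For $d\ge2$, unboundedness outside the local $L^2$ range was proved by Diestel and Grafakos \cite{DG} for the ball, by Grafakos and Reguera \cite{GR} for compact strictly convex sets, and by Gautam \cite{Gau} for domains with a curved coordinate slice. Grafakos and Li \cite{GL26} recently showed that the ball, and certain domains with similar tangent half-spaces, fail for all exponents. In the positive direction, a generic half-space gives the triangular Hilbert transform. This operator is now known to be bounded at the symmetric point \cite{OAI} and in the whole open Banach triangle \cite{LLWW}.

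None of these negative results is a characterization. Gautam pointed out that nonzero curvature is not the right condition, because cylinders over Muscalu's curves give bounded operators. He left open the case of curved boundaries with flat slices, as well as one triangle of exponents for boundaries that are curved in only one family of slices. We shall see that his cylinders are the only curved examples that behave like half-spaces.

It is convenient to treat the three frequencies $\xi$, $\eta$ and $\zeta=-\xi-\eta$ alike. To a symbol $m$ we attach the form
\[
\Lambda_m(f_1,f_2,f_3)=\iint m(\xi,\eta)\hat f_1(\xi)\hat f_2(\eta)\hat f_3(\zeta)\dd\xi\dd\eta .
\]
Exponent triples $\vp=(p_1,p_2,p_3)$ always satisfy $1<p_j<\infty$ and $\sum1/p_j=1$. We say that $m$ is of \emph{type $\vp$} if $|\Lambda_m(f_1,f_2,f_3)|\le C\prod\|f_j\|_{p_j}$. For $m=\chi_D$ this means that $\T_D$ maps $L^{p_1}\times L^{p_2}$ to $L^{p_3'}$. The first, second and third \emph{slices} are the planes on which $\xi$, $\eta$ and $\zeta$, respectively, are constant. Gautam's theorem says that, for $d=2$, a boundary that meets a $j$-th slice in a curve of nonzero curvature excludes all types with $p_i<2$ for some $i\ne j$.

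Throughout, $U\subset\R^{2d}$ is open, $\phi\in C^\infty(U)$, and
\[
D\cap U=\{\phi>0\},\qquad \Sigma=\{\phi=0\},\qquad a=\nabla_\xi\phi,\qquad b=\nabla_\eta\phi,
\]
with $(a,b)\ne0$ on $\Sigma$. We call $D$ \emph{locally of type $\vp$} if $\psi\chi_D$ is of type $\vp$ for every $\psi\in C_c^\infty(U)$; this is implied by the corresponding bound for $\T_D$. The same terminology applies to the \emph{Riesz means} $\psi\phi_+^\delta$ of order $\delta>0$.

The hypersurface $\Sigma$ is \emph{transverse} if $a$, $b$ and $a-b$ do not vanish on it, that is, if it is nowhere tangent to a slice. It is a \emph{twisted cylinder} if there are nonzero vectors $e,e'\in\R^d$ such that, near each of its points, $\Sigma$ has the form
\[
\{(\xi,\eta):(\xi\cdot e,\eta\cdot e')\in\gamma\}
\]
for a smooth plane curve $\gamma$. It is a \emph{cylinder} if one can take $e=e'$.

\begin{maintheorem}
Let $d\ge2$, let $\Sigma$ be connected and transverse, and fix a triple $\vp$ with $p_3<4/3$.
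\begin{enumerate}
\item[(a)] If $D$ is locally of type $\vp$, then $\Sigma$ is a twisted cylinder.
\item[(b)] The Riesz means of all positive orders are locally of type $\vp$ if and only if $\Sigma$ is a twisted cylinder.
\item[(c)] The following are equivalent:
\begin{enumerate}
\item[(i)] $D$ is locally of every type;
\item[(ii)] $D$ is locally of type $\vp$, and of some type $\vq$ with $\min(q_1,q_2)<2$;
\item[(iii)] $\Sigma$ is a cylinder or lies in a hyperplane.
\end{enumerate}
\end{enumerate}
\end{maintheorem}

The implication from (iii) to (i) is a consequence of \cite{Mus,LLWW}; the contribution of (c) is that there are no other examples. The threshold $4/3$ in (b) is sharp (see Section \ref{remarks}). We do not prove the converse of (a) for the sharp cutoff: part (b) gives it only after an arbitrarily small smoothing.

In dimension $d=2$ we obtain a structure theorem for all exponents outside the local $L^2$ range. Here we write $\xi=(\xi_1,\xi_2)$ and $\eta=(\eta_1,\eta_2)$. An \emph{admissible change of variables} is a translation followed by a map $(\xi,\eta)\mapsto(A\xi,A\eta)$ with $A$ invertible.

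\begin{theorem}\label{corner}
Let $d=2$, let $\Sigma$ be transverse, and suppose that $D$ is locally of type $\vp$ with $p_3<2$. Near each point of a dense open subset of $\Sigma$, one of the following holds after an admissible change of variables and a possible exchange of $(\xi,p_1)$ with $(\eta,p_2)$.
\begin{enumerate}
\item[(A)] $\Sigma$ is a twisted cylinder.
\item[(B)] $\Sigma=\{\xi\cdot n(\eta\cdot e)=c(\eta\cdot e)\}$, where $n$ and $c$ are smooth functions of one variable, $|n|=1$ and $n'\ne0$. In this case $2/p_1+1/p_2\ge1/2$.
\item[(C)] $\Sigma=\{\xi_2+\eta_2=\xi_1\eta_1\}$. In this case $p_3\ge4/3$.
\end{enumerate}
\end{theorem}

Up to a permutation of the frequencies, the quadric (C) is the boundary of the exotic domain proposed in \cite[Section 6]{Gau}. It turns out to be the only domain of its kind in the following sense.

\begin{corollary}\label{two}
Let $d=2$ and let $\Sigma$ be transverse. Suppose that $D$ is locally of types $\vp$ and $\vq$, where $p_i<2$, $q_j<2$ and $i\ne j$. Near each point of a dense open subset, $\Sigma$ is a hyperplane, a cylinder, or the quadric \textup{(C)}, up to an admissible change of variables and a permutation of $\xi,\eta,\zeta$.
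\end{corollary}

In view of Muscalu's theorem, one might expect every boundary close to a generic hyperplane to give a bounded operator at least in the local $L^2$ range. This is false. Recall that the half-space $\{\xi_1+\eta_2>0\}$ of the triangular Hilbert transform is of every type.

\begin{theorem}\label{cubic}
Let $\omega\in C^\infty(\R)$ satisfy $\omega(0)=0$ and $\omega>0$ on $(0,1]$, and let
\[
D=\{\xi_1+\eta_2>\omega(\xi_1)\,\omega(\xi_1+\eta_1)\,\omega(\xi_2+\eta_2)\}\subset\R^2\times\R^2 .
\]
If $\psi\in C_c^\infty(\R^4)$ and $\psi(0)\ne0$, then $\psi\chi_D$ is not of any type $\vp$.
\end{theorem}

The choice $\omega(u)=u$ gives a cubic hypersurface. The choice $\omega(u)=e^{-1/u^2}$ gives one that agrees with the hyperplane to infinite order at the origin.

The idea behind the Main Theorem is to use the whole second fundamental form of $\Sigma$. Slice curvature is the part that pairs a slice with itself, and Besicovitch sets detect it. The part that pairs two different slices is a rotational curvature in the sense of \cite[Chapter XI]{Ste}, and it is detected by two families of tubes aimed at a common point. Such focusing examples are familiar from the Bochner--Riesz problem and from C\'ordoba's square function \cite{Cor}. What they give here, together with the symmetry of the second fundamental form, is enough information to integrate. A comparable local classification for linear Schur multipliers is due to Parcet, de la Salle and Tablate \cite{PST}. Theorem \ref{cubic} uses neither tubes nor Besicovitch sets: there the boundary is made to discard one half of the kernel $1/t$.

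\section{Notations and preliminaries}\label{notations}

We write $A\lesssim B$ for $A\le CB$. The constant may depend on the exponents, on $\delta$ and on the fixed geometric data, but not on the test functions or on the large parameters $N,n,R$. We put $\M_\theta f(x)=e^{2\pi i\theta\cdot x}f(x)$.

Admissible changes of variables preserve the norm of $\Lambda_m$. Multiplying $m$ by $\psi\in C_c^\infty$ preserves its type, since $\Lambda_{\psi m}$ is an average of $\Lambda_m$ over translates of $f_1$ and $f_2$ with an integrable weight. Hence local type may be checked near one point of $\Sigma$ at a time. A permutation of $\xi,\eta,\zeta$ permutes the exponents, the slices and, up to sign, the vectors
\[
w_1=b,\qquad w_2=-a,\qquad w_3=a-b .
\]

A vector-valued function $w$ on $\Sigma$ \emph{turns} along a tangent vector $X$ if $w$ and $\partial_Xw$ are linearly independent. Let $B$ be the restriction of the Hessian of $\phi$ to $T\Sigma$; it is a nonzero multiple of the second fundamental form. At a transverse point the $j$-th slice meets $\Sigma$ in a smooth manifold with tangent space $V_j$, where
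\[
V_1=\{(0,Y):Y\perp w_1\},\quad V_2=\{(Y,0):Y\perp w_2\},\quad V_3=\{(Y,-Y):Y\perp w_3\}.
\]
A point is \emph{nondegenerate} if $a$ and $b$ are linearly independent there.

\begin{lemma}\label{turn}
At a transverse point, $w_j$ turns along $X$ if and only if $B(X,V_j)\ne0$. At a nondegenerate point, $T\Sigma=V_1+V_2+V_3$.
\end{lemma}

\begin{proof}
For $(Y,0)\in V_2$ we have $B(X,(Y,0))=Y\cdot\partial_Xa$. This vanishes for all $Y\perp a$ exactly when $\partial_Xa$ is a multiple of $a$. The other two cases are the same. Next, $V_1\oplus V_2$ has codimension one in $T\Sigma$. At a nondegenerate point there is a vector $Y\perp a-b$ with $Y\cdot a\ne0$, and then $(Y,-Y)$ lies in $V_3$ but not in $V_1\oplus V_2$.
\end{proof}

Let $0\le\delta<1$, with $s_+^0=\chi_{(0,\infty)}(s)$. The function $s_+^\delta$ is the Fourier transform of a distribution $k_\delta$ that equals $c_\pm|t|^{-1-\delta}$ for $\pm t>0$, with constants $c_\pm\ne0$. Call three compactly supported functions \emph{separated} if no point lies in all three supports. For separated $f_j\in C_c^\infty$ and $(a,b)\ne0$, the form with symbol $(a\cdot\xi+b\cdot\eta)_+^\delta$ is therefore
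\begin{equation}\label{tangent}
\widetilde\Lambda_{a,b}(f_1,f_2,f_3)=\int_\R k_\delta(t)\int_{\R^d}f_1(x-ta)f_2(x-tb)f_3(x)\dd x\dd t .
\end{equation}
The inner integral is supported in a compact subset of $\R\setminus\{0\}$.

We use two positive results, both only in the proof that (iii) implies (i).

\begin{theorem}[{Muscalu \cite[Theorem 2.1.1]{Mus}}]\label{mus}
If $d=1$ and the curve $\Sigma$ is transverse, then $D$ is locally of every type.
\end{theorem}

\begin{theorem}[{Li, Liu, Wang and Wu \cite[Theorem B]{LLWW}}]\label{tht}
For every $\vp$, the forms
\[
\int_{\R^2}\int_{\varepsilon<|t|<L}f_1(x+t,y)f_2(x,y+t)f_3(x,y)\,\frac{\mathrm dt}t\dd x\dd y
\]
are bounded on $L^{p_1}\times L^{p_2}\times L^{p_3}$, uniformly in $\varepsilon$ and $L$. In particular, the characteristic function of $\{\xi_1+\eta_2>0\}$ is of every type.
\end{theorem}

We also need the standard digit construction of Besicovitch sets (see \cite{Kei}), with control on both sides of the compressed region. For $\nu\in\{0,1\}^n$ put
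\[
L_\nu(x)=\sum_{k=1}^n\nu_k\Big(x-\frac kn\Big)2^{-k},\qquad
S_\nu=\{(x,y):|y-L_\nu(x)|\le2^{-n}\}.
\]
The strip $S_\nu$ has slope $u_\nu=\sum_k\nu_k2^{-k}\in[0,1]$.

\begin{lemma}\label{bes}
The part of $\bigcup S_\nu$ over $0\le x\le1$ has area $O(1/n)$. The strips have bounded overlap over $x\ge2$. For $2\le|x|\le C$, the vertical section of $\bigcup S_\nu$ at $x$ has length at least $c(C)>0$.
\end{lemma}

\begin{proof}
Write $c_j=(x-j/n)2^{-j}$. If $(k-1)/n\le x\le k/n$, then $\sum_{j\ge k}|c_j|\le4\cdot2^{-k}/n$. Fixing the first $k-1$ digits, we see that the section at $x$ has length $O(1/n+2^{k-n})$. Summing over $k$ gives the first claim.

If $x\ge2$, then $c_k-\sum_{j>k}c_j\ge2^{-n}$ for all $k$. The $2^n$ numbers $L_\nu(x)$ are thus $2^{-n}$-separated. This gives the second claim, and the third for $x\ge2$.

If $-C\le x\le-2$, then $|c_k|-\sum_{j>k}|c_j|\le(C+1)2^{-n}$. As $\nu$ increases lexicographically, $-L_\nu(x)$ passes from $0$ to a value at least $1$, and each upward step is at most $(C+1)2^{-n}$. The third claim follows.
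\end{proof}

\section{Square function estimates}

The next lemma is a local and quantitative form of \cite[Lemma 3.1]{Gau}, which descends from the lemma of Meyer in \cite{Fef}.

\begin{lemma}\label{meyer}
Let $0\le\delta<1$, let $K\subset\Sigma$ be compact, and let $\psi\in C_c^\infty(U)$ equal $1$ near $K$. Suppose that $\psi\phi_+^\delta$ is of type $\vp$. For $1\le n\le N$, let $P^n\in K$, let $\widetilde\Lambda_n$ be the form \eqref{tangent} with $(a,b)=\nabla\phi(P^n)$, and let $f_1^n,f_2^n,f_3^n\in C_c^\infty$ be separated. Then, for all large $R$,
\begin{equation}\label{sq}
\Big|\sum_n\widetilde\Lambda_n(f_1^n,f_2^n,f_3^n)\Big|\lesssim R^\delta A_1A_2A_3+R^{-1/4}\sum_nE_n ,
\end{equation}
where
\[
A_j=\Big\|\Big(\sum_n|f_j^n|^2\Big)^{1/2}\Big\|_{p_j},\qquad
E_n=\sup_{\xi,\eta}\,(1+|\xi|+|\eta|)^{2d+3}\big|\hat f_1^n(\xi)\hat f_2^n(\eta)\hat f_3^n(\zeta)\big| .
\]
If all $P^n$ lie in one $j$-th slice and $f_j^n=f_j$ for all $n$, then one may take $A_j=\|f_j\|_{p_j}$ for that index $j$.

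If $\delta=0$, the last term in \eqref{sq} may be omitted, and the functions need only be bounded, compactly supported and separated.
\end{lemma}

\begin{proof}
The symbol $m(\Xi)=R^\delta(\psi\phi_+^\delta)(\Xi/R)$ has norm $O(R^\delta)$. Let $\xi^n,\eta^n,\zeta^n$ be the three frequencies of $P^n$, and let $\epsilon_n,\epsilon_n'$ be independent random signs. Set
\[
F_1=\sum_n\epsilon_n\M_{R\xi^n}f_1^n,\quad
F_2=\sum_n\epsilon_n'\M_{R\eta^n}f_2^n,\quad
F_3=\sum_n\epsilon_n\epsilon_n'\M_{R\zeta^n}f_3^n .
\]
Then
\[
\mathbb E\,\Lambda_m(F_1,F_2,F_3)=\sum_n\Lambda_{m(RP^n+\,\cdot\,)}(f_1^n,f_2^n,f_3^n).
\]
By the inequalities of H\"older and Khintchine, this is $O(R^\delta A_1A_2A_3)$. In the case of a common $j$-th slice, take for $F_j$ the single modulate of $f_j$, and use the signs $\epsilon_n$ in both of the other sums.

It remains to compare symbols. For $P\in K$ put $v=\nabla\phi(P)$ and
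\[
\Delta(\Xi)=|m(RP+\Xi)-(v\cdot\Xi)_+^\delta| .
\]
We always have $\Delta(\Xi)\lesssim1+|\Xi|$. If $|\Xi|\le R^{1/4}$, then $\psi(P+\Xi/R)=1$ and $R\phi(P+\Xi/R)=v\cdot\Xi+O(R^{-1/2})$. On this ball, therefore, $\Delta\lesssim R^{-1/4}$ outside the slab $|v\cdot\Xi|<R^{-1/4}$, and $\Delta\lesssim1$ inside it. Hence
\[
\int\Delta(\Xi)(1+|\Xi|)^{-2d-3}\dd\Xi\lesssim R^{-1/4},
\]
which proves \eqref{sq}.

For $\delta=0$, let $R\to\infty$. Then approximate bounded functions by mollification. Separation persists, so $t$ stays in a fixed compact subset of $\R\setminus\{0\}$ and both sides converge.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

We begin with two propositions about a smooth curve $u\mapsto P(u)$ in $\Sigma$. In both, ``turns'' means ``turns along $P'(0)$'', and transversality is not assumed.

\begin{proposition}\label{focus}
Suppose that either $D$, or the Riesz means of all positive orders, are locally of type $\vp$. Suppose also that $a$ turns.
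\begin{enumerate}
\item If $b$ turns, or if $\eta$ is constant on the curve, then $p_3\ge4/3$.
\item If $\zeta$ is constant on the curve, then $2/p_1+1/p_2\ge1/2$.
\item If $b$ turns and $\zeta$ is constant on the curve, then $p_3\ge2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\rho>0$ so that, on $[0,\rho]$, the vector $a$ does not vanish and the angle between $a(P(u))$ and $a(P(u'))$ is comparable to $|u-u'|$. If $b$ turns, require the same of $b$. Let $P^n=P(n\rho/N)$, and write $a^n,b^n$ for the values of $a,b$ there.

By a bump on a set we mean a function with values in $[0,1]$ that equals $1$ within distance $1/N$ of the set, vanishes beyond distance $2/N$, and has $k$-th derivatives of size $O(N^k)$. Let $f_3^n=f_3$ be a bump on the origin. Let $f_1^n$ be a bump on the segment from $-a^n$ to $-2a^n$, and let $f_2^n$ be a bump on the segment from $-b^n$ to $-2b^n$. If $\eta$ is constant, let $f_2^n=f_2$ be instead one bump on the union of these last segments.

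For large $N$ the functions are separated. The inner integral in \eqref{tangent} is nonnegative, vanishes for $t<1/2$, and is at least a constant times $N^{-d}$ for $1\le t\le2$. So the left side of \eqref{sq} is $\gtrsim N^{1-d}$. Also $E_n\lesssim N^{4d+6}$. Taking $R=N^C$, with $C$ depending only on $d$, we can absorb the error term and obtain
\begin{equation}\label{count}
N^{1-d}\lesssim N^{C\delta}A_1A_2A_3 .
\end{equation}
Here $\delta$ is either zero or as small as we please.

The supports of the $f_1^n$ are $N$ tubes of volume $O(N^{1-d})$. They have bounded overlap, because they lie at distance $\gtrsim1$ from the origin on rays whose directions are $c/N$-separated. Thus $A_1\lesssim N^{(2-d)/p_1}$. For the other two factors we have
\begin{align*}
A_2&\lesssim N^{(2-d)/p_2}&&\text{if $b$ turns or $\eta$ is constant},\\
A_2&\lesssim N^{1/2+(1-d)/p_2}&&\text{if $p_2\ge2$, by Minkowski's inequality},\\
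A_3&\lesssim N^{1/2-d/p_3}&&\text{in general},\\
A_3&\lesssim N^{-d/p_3}&&\text{if $\zeta$ is constant}.
\end{align*}
Insert these bounds in \eqref{count} and let $N\to\infty$. In case (1) we get $1-d\le\frac52-d-\frac2{p_3}$, and in case (3) we get $1-d\le2-d-\frac2{p_3}$. In case (2) there is nothing to prove if $p_2<2$, and otherwise we get $1-d\le\frac12-d+\frac2{p_1}+\frac1{p_2}$. These are the three assertions.
\end{proof}

The second proposition is a local version of the arguments of \cite{Gau} (first alternative) and \cite{DG,GR} (second alternative).

\begin{proposition}\label{kakeya}
Suppose that $D$ is locally of type $\vp$ and that $a$ turns. If $\eta$ is constant on the curve, or if $b$ is a nonzero multiple of $a$ at every point of the curve, then $p_3\ge2$.
\end{proposition}

\begin{proof}
After a linear change of variables and a reparametrization of a short subarc, the first two coordinates of $a(P(u))$ are $\lambda(u)(1,u)$ for $0\le u\le1$, with $\lambda\ne0$. We use the points $P(u_\nu)$ and the strips $S_\nu$ of Lemma \ref{bes}. We describe the test functions in the first two coordinates $(x,y)$. If $d>2$, they are to be multiplied by characteristic functions of balls in the remaining coordinates, of radius $1$ for $f_3^\nu$ and of a large fixed radius for the others.

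Under the first alternative let $I=[2,3]$. Under the second, write $b=\mu(u)a$ and let $I=\pm[L,L+1]$, where the sign is that of $\mu$. Choose $L\ge2$ and $C$ so that $x\in[0,1]$ and $x+s\in I$ imply $2\le x+\mu(u)s\le C$ for all $u$.

Let $f_3^\nu$ be the characteristic function of $S_\nu\cap\{0\le x\le1\}$. Choose disjoint sets $G_\nu\subset S_\nu\cap\{x\in I\}$ whose union is $\bigcup S_\nu\cap\{x\in I\}$, and put $f_1^\nu=\chi_{G_\nu}$. Under the first alternative, let $f_2$ be the characteristic function of one large fixed ball. Under the second, let $f_2^\nu$ be the characteristic function of $S_\nu\cap\{2\le x\le C\}$.

In \eqref{tangent}, with $\delta=0$, the second factor now equals $1$ wherever the other two are nonzero. On that set $t$ has a fixed sign and $|t|\sim1$. Since $S_\nu$ is invariant under translation along $(1,u_\nu)$, Lemma \ref{bes} gives
\[
\Big|\sum_\nu\widetilde\Lambda_\nu(f_1^\nu,f_2^\nu,f_3^\nu)\Big|\gtrsim\sum_\nu|G_\nu|\gtrsim1,
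\qquad A_1\lesssim1,\qquad A_2\lesssim1 .
\]
The function $(\sum_\nu|f_3^\nu|^2)^{1/2}$ has bounded $L^2$ norm and a support of measure $O(1/n)$. If $p_3<2$, then $A_3\lesssim n^{1/2-1/p_3}\to0$, contradicting Lemma \ref{meyer}.
\end{proof}

Permuting the frequencies in the first alternative and using Lemma \ref{turn}, we obtain Gautam's condition on a transverse $\Sigma$:
\begin{equation}\label{diag}
\text{if $D$ is locally of type $\vp$ and $p_i<2$, then $B(V_j,V_j)=0$ for $j\ne i$.}
\end{equation}

\subsection*{Part (a), and necessity in part (b)}
Since $p_3<4/3$, we have $2/p_1+1/p_2<1/2$. Thus each of the conclusions of Proposition \ref{focus} is false.

Suppose that the open set $\Sigma'\subset\Sigma$ on which $a$ turns along some tangent vector is nonempty. If $a$ and $b$ were parallel throughout $\Sigma'$, they would turn together, contrary to Proposition \ref{focus}(1). So $\Sigma'$ contains a nondegenerate point. By Lemma \ref{turn}, at that point $B(V_2,V_j)\ne0$ for some $j$.

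If $j=2$, then $a$ turns along a curve in a second slice, contrary to (1). If $j=3$, it turns along a curve in a third slice, contrary to (2). If $j=1$, the symmetry of $B$ shows that $a$ turns along some $X\in V_1$ and that $b$ turns along some $X'\in V_2$. Then both turn along one of $X$, $X'$ and $X+X'$, again contrary to (1).

Hence $a$ never turns, and by symmetry neither does $b$. As $\Sigma$ is connected, $a$ and $b$ are multiples of fixed vectors $e$ and $e'$. All constant vector fields with values in $e^\perp\times(e')^\perp$ are then tangent to $\Sigma$. So $\Sigma$ is locally invariant under these translations, which says that it is a twisted cylinder.

\subsection*{Sufficiency in part (b)}
We prove the bound whenever $p_1,p_2>2$. The method, a Fourier expansion followed by the Cauchy--Schwarz inequality, is the one used for the ball in \cite{BGSY,JLV}.

By transversality, and after replacing $e$ by $-e$ if necessary, $\phi$ is locally a positive smooth multiple of $\xi\cdot e-h(\eta\cdot e')$, where $h'\ne0$ on an interval $J$. It suffices to treat the symbol
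\[
\kappa\big(\xi\cdot e-h(\eta\cdot e')\big)\,\beta(\eta\cdot e'),
\]
where $\beta\in C_c^\infty(J)$ and $\kappa(s)$ is $s_+^\delta$ times a smooth cutoff. Write $\kappa=\hat k$, so that $|k(t)|\lesssim(1+|t|)^{-1-\delta}$. The associated operator is
\[
\T(f,g)(x)=\int k(t)f(x-te)\,W_tg(x)\dd t ,
\]
where $W_t$ acts on each line parallel to $e'$ as the one-dimensional multiplier $\beta e^{2\pi ith}$.

On the real line, with $M$ the Hardy--Littlewood maximal operator, we claim that
\begin{equation}\label{kato}
\frac1L\int_{|t|\le L}|W_tg(y)|^2\dd t\lesssim M(|g|^2)(y),\qquad L\ge1 .
\end{equation}
Let $g_1$ be the restriction of $g$ to $[y-CL,y+CL]$, where $C>2\sup_{\operatorname{supp}\beta}|h'|$. The substitution $\tau=h(\eta)$ and Plancherel's theorem in $t$ give
\[
\int_\R|W_tg_1(y)|^2\dd t\lesssim\|g_1\|_2^2\lesssim L\,M(|g|^2)(y).
\]
For $|t|\le L$ and $|s|>CL$, two integrations by parts show that the kernel of $W_t$ at $s$ is $O(s^{-2})$. Hence $|W_t(g-g_1)(y)|\lesssim Mg(y)$, and \eqref{kato} follows.

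Split the $t$-integral dyadically and apply the Cauchy--Schwarz inequality. This gives
\[
|\T(f,g)|\lesssim\sum_{l\ge0}2^{-l\delta}\,M_e(|f|^2)^{1/2}\,M_{e'}(|g|^2)^{1/2},
\]
where $M_e$ and $M_{e'}$ are maximal operators along lines. The maximal theorem and H\"older's inequality finish the proof.

\subsection*{Part (c)}
Clearly (i) implies (ii). Assume (ii). By (a), $\Sigma$ is a twisted cylinder, and it is a cylinder if $e$ and $e'$ are parallel. Otherwise every point is nondegenerate. Since $a$ and $b$ never turn, $V_1$ and $V_2$ lie in the kernel of $B$. By \eqref{diag} applied to $\vq$, we also have $B(V_3,V_3)=0$. Lemma \ref{turn} gives $B=0$, so the connected hypersurface $\Sigma$ lies in a hyperplane.

Finally assume (iii). For a cylinder the curve $\gamma$ is transverse. We apply Theorem \ref{mus} on each line parallel to $e$, and then use H\"older's inequality in the remaining variables. A transverse hyperplane that is not a cylinder becomes $\{\xi_1+\eta_2=0\}$ after an admissible change of variables. There we apply Theorem \ref{tht} in the first two coordinates in the same way. This completes the proof of the Main Theorem.\hfill$\Box$

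\section{Unboundedness in the remaining range outside local $L^2$}\label{plane}

Let $d=2$. Near a nondegenerate point choose smooth vector fields $X_j$ spanning the lines $V_j$, and put $H_{ij}=B(X_i,X_j)$. By Lemma \ref{turn}, the $X_j$ form a frame, and $H_{ij}\ne0$ if and only if $w_i$ turns along $X_j$.

\begin{lemma}\label{quadric}
Suppose that $H_{11}=H_{22}=H_{13}=0$ and $H_{12}\ne0$ near a nondegenerate point. Then, after an admissible change of variables, $\Sigma$ coincides near that point with $\{\xi_2+\eta_2=\xi_1\eta_1\}$.
\end{lemma}

\begin{proof}
Choose coordinates so that, at the given point, $a-b$ is parallel to $(1,0)$ and $b$ is parallel to $(0,1)$. Nearby, $b$ is parallel to $(s,1)$ for a smooth function $s$ on $\Sigma$. The hypotheses give $X_1s=X_3s=0$ and $X_2s\ne0$.

The maps $\xi$ and $\xi+\eta$ are submersions from $\Sigma$ to $\R^2$, whose fibres are the integral curves of $X_1$ and $X_3$. Hence locally $s=\sigma(\xi)=\tau(\xi+\eta)$ for smooth functions $\sigma,\tau$ with nonzero gradients. Along an integral curve of $X_1$, the point $\xi+\eta$ moves perpendicularly to $(s,1)$ within a level curve of $\tau$. So these level curves are lines $z_2+sz_1=k(s)$, with $k$ smooth. It follows that $\Sigma$ is given by
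\begin{equation}\label{ruled}
\eta_2+\sigma(\xi)\eta_1=\mu(\xi),\qquad\text{where }\mu=k(\sigma)-\xi_2-\sigma\xi_1 .
\end{equation}

Now $a$ is parallel to $\eta_1\nabla\sigma-\nabla\mu$, and $X_2s\ne0$ says that $\nabla\sigma$ is not parallel to $a$. Thus $(s,\mu)$ are local coordinates in the $\xi$-plane. In these coordinates write
\[
\xi_1=x(s,\mu),\qquad \xi_2=k(s)-\mu-sx(s,\mu).
\]
The second slices of $\Sigma$ are the curves $\mu=\eta_2+ms$ with $m=\eta_1$. They are straight in the $\xi$-plane because $H_{22}=0$. With $\partial=\partial_s+m\partial_\mu$, the resulting equation $\det(\partial\xi,\partial^2\xi)=0$ reads
\[
\partial x\,(k''-2\,\partial x)=\partial^2x\,(k'-m-x).
\]
At each point $(s,\mu)$ this holds for an interval of values of $m$, so we may compare coefficients.

The coefficients of $m^3$ and $m^2$ give $x_{\mu\mu}=0$ and $x_{s\mu}=x_\mu^2$. At the given point, the level curve of $\sigma$ is tangent to the $\xi$-component of $X_3$, which is perpendicular to $(1,0)$. Hence $x_\mu=0$ there. By uniqueness for the equation $y'=y^2$, we get $x_\mu\equiv0$. Thus $x=x(s)$, with $x'\ne0$. The remaining two coefficients give $x''=0$ and $k''=2x'$.

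Consequently $\sigma=\kappa\xi_1+s_0$ with $\kappa\ne0$, and $k(\sigma)-\kappa\xi_1^2$ is an affine function of $\xi_1$. So \eqref{ruled} says that $\xi_2+\eta_2+\kappa\xi_1\eta_1$ is an affine function of $(\xi_1,\eta_1)$. A translation removes that function, and a dilation of the second coordinate normalizes $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corner}]
On the interior of the set where $a$ and $b$ are parallel, neither can turn, by the second alternative of Proposition \ref{kakeya}. There $\Sigma$ is locally a cylinder. This interior and the set of nondegenerate points together form a dense open subset of $\Sigma$.

At nondegenerate points, \eqref{diag} gives $H_{11}=H_{22}=0$, and Proposition \ref{focus}(3) gives $H_{13}H_{23}=0$. On a dense open set, each $H_{ij}$ is locally either identically zero or nowhere zero. After exchanging $\xi$ and $\eta$ if necessary, we may assume that $H_{13}\equiv0$.

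If $H_{12}\ne0$, Lemma \ref{quadric} gives the quadric (C). Both $a$ and $b$ turn along $X_1+X_2$, so $p_3\ge4/3$ by Proposition \ref{focus}(1).

If $H_{12}\equiv0$, then $b$ never turns. Locally, therefore, $\Sigma=\{\eta\cdot e=\beta(\xi)\}$ for a fixed vector $e$, with $\nabla\beta$ parallel to $a$. Since $H_{22}=0$, the level curves $\{\beta=s\}$ are lines $\xi\cdot n(s)=c(s)$, where $|n|=1$. If $H_{23}\equiv0$, then $n$ is constant and we are in case (A). If $H_{23}\ne0$, then $n'\ne0$ and $a$ turns along a third slice. This is case (B), by Proposition \ref{focus}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{two}]
The interior of the degenerate set is handled as above. At nondegenerate points all three $H_{jj}$ vanish, by \eqref{diag}. As in the previous proof, we may work where each off-diagonal entry is identically zero or nowhere zero, and at least one of them is zero. If all are zero, $\Sigma$ is locally a hyperplane. Otherwise a permutation gives $H_{12}\ne0$ and $H_{13}\equiv0$, and Lemma \ref{quadric} applies.
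\end{proof}

We conclude the section with three examples that bear on the questions in \cite{Gau}.

The cone $\{\xi\cdot\eta=0\}$ is curved only in its third slices. For $\xi,\eta\ne0$, a suitable normalization of the $X_j$ gives $H_{13}=-|\xi|^2$ and $H_{23}=-|\eta|^2$. By Proposition \ref{focus}(3), the cone also fails in the triangle $p_3<2$ that Gautam's theorem omits.

The hypersurface $\{\det(\xi,\eta)=1\}$ has straight slices and only nondegenerate points. With $X_1=(0,\xi)$, $X_2=(\eta,0)$ and $X_3=(\zeta,-\zeta)$, all three off-diagonal entries of $H$ equal $\pm1$. So it fails whenever some $p_j<2$.

Gautam's domain $\{\eta_2>\xi_1\eta_1+\xi_1^2\}$ can be written as $\{\xi_2+\zeta_2<\xi_1\zeta_1\}$. On the quadric (C) we have $a=(-\eta_1,1)$ and $b=(-\xi_1,1)$. Thus $w_2$ turns along first slices, $w_1$ turns along second slices, and $a=b$ turns along a curve with $\xi_1=\eta_1$. We apply Proposition \ref{focus}(2), suitably permuted, and Proposition \ref{kakeya}, and then exchange $\eta$ with $\zeta$. It follows that Gautam's domain can be of type $\vp$ only if
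\[
p_2\ge2\qquad\text{and}\qquad\frac2{p_2}+\min\Big(\frac1{p_1},\frac1{p_3}\Big)\ge\frac12 .
\]
In particular, it fails near each vertex of the Banach triangle.

\section{Unboundedness in the local $L^2$ range}

We now prove Theorem \ref{cubic}. The test functions come from the modulation symmetries of the triangular Hilbert transform, which were used in \cite{KTZ} to derive Carleson's theorem from it. Suppose that $m=\psi\chi_D$ is of type $\vp$, and let $\phi$ be the difference of the two sides of the inequality defining $D$.

Fix $n$, and let the indices range over $1\le i,j\le n$ and $1\le k\le3n$. For small $\varepsilon>0$ choose $\alpha_i,s_k\in(0,1]$ with
\[
\omega(\alpha_i)=\varepsilon^{n+1-i},\qquad\omega(s_k)=\varepsilon^k,
\]
and put $R=\varepsilon^{-2n-5/2}$. All the $\alpha_i$ and $s_k$ tend to $0$ with $\varepsilon$. Define
\[
\xi^{jk}=(s_k,s_k+\alpha_j),\qquad\eta^{ik}=(\alpha_i-s_k,-s_k),\qquad\zeta^{ij}=-(\alpha_i,\alpha_j).
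\]
These three vectors sum to zero, and the point $P^{ijk}=(\xi^{jk},\eta^{ik})$ satisfies
\[
R\,\phi(P^{ijk})=-\varepsilon^{k-i-j-1/2}.
\]
Moreover $R\phi(P+\Xi/R)=R\phi(P)+\nabla\phi(P)\cdot\Xi+O(|\Xi|^2/R)$, and $\nabla\phi(0)=((1,0),(0,1))$. As $\varepsilon\to0$ we therefore have, for almost every $\Xi=(\xi,\eta)$,
\begin{equation}\label{limit}
m(P^{ijk}+\Xi/R)\longrightarrow
\begin{cases}
\psi(0)\,\chi_{\{\xi_1+\eta_2>0\}},&k>i+j,\\
0,&k\le i+j .
\end{cases}
\end{equation}

Fix a nonzero $\theta\in C_c^\infty((-1,0))$ with $0\le\theta\le1$, and put $\theta_l(x)=\theta(nx-l)$. Set
\[
f_1^{jk}=\theta_j(y)\theta_k(x+y),\qquad f_2^{ik}=\theta_i(x)\theta_k(x+y),\qquad f_3^{ij}=\theta_i(x)\theta_j(y).
\]
With independent random signs $\epsilon_i,\epsilon_j',\epsilon_k''$, let
\[
F_1=\sum_{j,k}\epsilon_j'\epsilon_k''\M_{R\xi^{jk}}f_1^{jk},\quad
F_2=\sum_{i,k}\epsilon_i\epsilon_k''\M_{R\eta^{ik}}f_2^{ik},\quad
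F_3=\sum_{i,j}\epsilon_i\epsilon_j'\M_{R\zeta^{ij}}f_3^{ij}.
\]
In each sum the terms have disjoint supports. Hence $|F_1|,|F_2|,|F_3|\le1$, and all three functions are supported in $[-1,3]^2$. Test the dilated symbol $m(\,\cdot/R)$ on them and take expectations. This gives
\[
\Big|\sum_{i,j,k}\Lambda_{m(P^{ijk}+\,\cdot/R)}(f_1^{jk},f_2^{ik},f_3^{ij})\Big|\lesssim1 .
\]

Now let $\varepsilon\to0$, using \eqref{limit} and dominated convergence. For $k>i+j$ the three functions are separated, so \eqref{tangent} applies with $\delta=0$, $a=(1,0)$ and $b=(0,1)$. Substituting $z=x+y-t$, we obtain
\[
\sum_{k>i+j}\iiint\frac{\theta_i(x)^2\,\theta_j(y)^2\,\theta_k(z)^2}{z-x-y}\dd x\dd y\dd z\lesssim1 .
\]
On the support of each integrand, $0<z-x-y<(k-i-j+2)/n$. The left side is thus at least a constant times
\[
n^{-2}\sum_{i,j}\ \sum_{i+j<k\le3n}\frac1{k-i-j+2}\gtrsim\log n .
\]
This is impossible for large $n$, and Theorem \ref{cubic} is proved.\hfill$\Box$

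\section{Open directions and remarks}\label{remarks}

\subsection{Open directions}

\subsubsection*{Twisted cylinders}
For $p_3<4/3$, the only transverse case left undecided is that of the sharp cutoff for a curved twisted cylinder with $e$ and $e'$ independent. A model is $\{\xi_1>\eta_2^2\}$ near a point with $\eta_2\ne0$. A positive answer would turn part (a) of the Main Theorem into an equivalence. It would also contain Theorem \ref{tht} for these exponents, by passage to a tangent half-space.

\subsubsection*{The families \textup{(B)} and \textup{(C)}}
Theorem \ref{corner} gives necessary conditions only. We do not know whether any hypersurface in these two families bounds a local multiplier outside the local $L^2$ range.

\subsubsection*{The local $L^2$ range}
By Theorem \ref{cubic}, a characterization in this range cannot be phrased in terms of the Taylor series of $\Sigma$ at one point. Our example uses a point at which $H_{12}$, $H_{13}$ and $H_{23}$ all vanish. It would be interesting to know whether failure can occur near a nondegenerate point where none of them does.

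\subsection{Remarks}
\begin{enumerate}
\item The threshold $4/3$ in part (b) cannot be raised. Take $d=2$ and $\phi=\eta_2-|\xi|^2$ near a point with $|\xi|=1$. This hypersurface is transverse and is not a twisted cylinder. Let $W_t$ have symbol $\beta(\xi)e^{2\pi it|\xi|^2}$, with $\beta$ smooth and supported near that value of $\xi$. By Plancherel's theorem in $t$, Carbery's square function estimate \cite{Car} gives
\[
\Big\|\Big(\frac1L\int_{|t|\le L}|W_tf|^2\dd t\Big)^{1/2}\Big\|_4\lesssim_\varepsilon L^\varepsilon\|f\|_4 .
\]
Using this in place of \eqref{kato}, with the roles of $f$ and $g$ exchanged, we find that the Riesz means of all positive orders are locally of type $\vp$ for $p_1=4$ and every $p_2>2$. As $p_2\to\infty$, the exponent $p_3$ decreases to $4/3$.

\item For an arbitrary smooth boundary, the Main Theorem applies to each connected component of the set of transverse points. On an open piece of the boundary where one of the $w_j$ vanishes identically, the symbol locally depends on a single frequency, and the problem is a linear one.
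\end{enumerate}

\begin{thebibliography}{LLWW26}

\bibitem[BGSY15]{BGSY} F. Bernicot, L. Grafakos, L. Song and L. Yan, \emph{The bilinear Bochner--Riesz problem}, J. Anal. Math. \textbf{127} (2015).

\bibitem[Car83]{Car} A. Carbery, \emph{The boundedness of the maximal Bochner--Riesz operator on $L^4(\R^2)$}, Duke Math. J. \textbf{50} (1983).

\bibitem[C\'or82]{Cor} A. C\'ordoba, \emph{Geometric Fourier analysis}, Ann. Inst. Fourier (Grenoble) \textbf{32} (1982).

\bibitem[DG07]{DG} G. Diestel and L. Grafakos, \emph{Unboundedness of the ball bilinear multiplier operator}, Nagoya Math. J. \textbf{185} (2007).

\bibitem[Fef71]{Fef} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. (2) \textbf{94} (1971).

\bibitem[Gau09]{Gau} S. Z. Gautam, \emph{On curvature and the bilinear multiplier problem}, arXiv:0907.4216.

\bibitem[GL06]{GL06} L. Grafakos and X. Li, \emph{The disc as a bilinear multiplier}, Amer. J. Math. \textbf{128} (2006).

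\bibitem[GL26]{GL26} L. Grafakos and X. Li, \emph{On the bilinear ball multiplier}, arXiv:2612.39957.

\bibitem[GR]{GR} L. Grafakos and M. C. Reguera, \emph{The bilinear multiplier problem for strictly convex compact sets}.

\bibitem[JLV18]{JLV} E. Jeong, S. Lee and A. Vargas, \emph{Improved bound for the bilinear Bochner--Riesz operator}, Math. Ann. \textbf{372} (2018).

\bibitem[Kei99]{Kei} U. Keich, \emph{On $L^p$ bounds for Kakeya's maximal function and the Minkowski dimension in $\R^2$}, Bull. London Math. Soc. \textbf{31} (1999).

\bibitem[KTZ15]{KTZ} V. Kova\v c, C. Thiele and P. Zorin-Kranich, \emph{Dyadic triangular Hilbert transform of two general functions and one not too general function}, Forum Math. Sigma \textbf{3} (2015).

\bibitem[LLWW26]{LLWW} W. Li, B. Liu, H. Wang and S. Wu, \emph{The triangular Hilbert transform: the full H\"older range and maximal truncations}, arXiv:2612.22040.

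\bibitem[Mus00]{Mus} C. Muscalu, \emph{$L^p$ estimates for multipliers given by singular symbols}, Ph.D. thesis, Brown University, 2000.

\bibitem[Ope26]{OAI} OpenAI, \emph{The maximal triangular Hilbert transform at the symmetric point}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[PST23]{PST} J. Parcet, M. de la Salle and E. Tablate, \emph{The local geometry of idempotent Schur multipliers}, arXiv:2312.02895.

\bibitem[Ste93]{Ste} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\end{thebibliography}
\end{document}
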